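\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Adm}{\operatorname{Adm}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\HS}{\operatorname{HS}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
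\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fO}{\mathfrak O}
\newcommand{\fP}{\mathfrak P}
\newcommand{\git}{/\!\!/}

\title{Fractional degrees and Popov's conjecture on equidimensional representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $V$ be a representation of a reductive group $G$ over an algebraically closed field $k$ of characteristic zero. If $k[V]$ is a free module over $k[V]^G$, then all fibers of $V\to V\git G$ have the same dimension. In 1976, Popov conjectured that the converse holds when $G$ is connected and semisimple~\cite{popov}. This statement, like its extension to connected reductive groups, is often called the Russian conjecture; see~\cite[\S8]{pv}.

We prove the conjecture for every connected reductive group (see Corollary~\ref{cor:popov}). It follows from a statement in which no group is given: a normal cone that is an equidimensional graded image of affine space is a finite quotient of affine space (see Theorem~\ref{thm:main}). The same statement determines all normal varieties that are images of projective space (see Corollary~\ref{cor:proj}).

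The conjecture was known for simple groups~\cite{popov,schwarz,adamovich}, for irreducible representations of semisimple groups~\cite{littelmann}, and for groups with two simple factors~\cite{wehlau2}, in each case by classification. It was also known for tori~\cite{wehlau1} and for semisimple groups with two-dimensional quotient~\cite{kempf}. To our knowledge the general case has remained open. Remark~\ref{rmk} lists the earlier ideas on which our proof draws.

\bigskip

An example shows the method. Let $GL_3$ act on $3\times 3$ matrices by conjugation, so that the ring of invariants is $R=k[e_1,e_2,e_3]$ with $\deg e_i=i$. We would like to discover that $Y=\Spec R$ is an affine space by using only curves in $Y$. A line of matrices gives a curve $\bA^1\to Y$ along which $e_1,e_2,e_3$ are polynomials of degrees $1,2,3$. Assign to any polynomial curve the number $c=\max_i \frac1i\deg e_i(t)$. Now take the general curve with given degrees, and let the coefficients that achieve this maximum tend to zero. Repeating the process gives
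\[
\begin{array}{c|cccc}
\text{degrees}&(1,2,3)&(0,1,2)&(0,1,1)&(0,0,1)\\ \hline
c&1&2/3&1/2&1/3
\end{array}
\]
The curves in the last family are the orbits of $\partial/\partial e_3$, and this vector field splits off a factor $\bA^1$ from $Y$. No curve in $V$ has degree strictly between $0$ and $1$, so the descent has to take place in $Y$, with fractional degrees, before we know that $Y$ is smooth.

\bigskip

Related numbers appear in work of Erman~\cite{erman}, who builds on Avramov and Buchweitz~\cite{ab}. For graded modules $M,N$ over a graded ring $R$, he reads off fractional intersection numbers on the singular cone $\Spec R$ from the behavior at $z=1$ of
\begin{equation}\label{eqn:chi}\tag{*}
\chi(M,N)(z):=\sum_{i\geq 0}(-1)^i\HS_{\Tor_i^R(M,N)}(z)=\frac{\HS_M(z)\HS_N(z)}{\HS_R(z)},
\end{equation}
where $\HS$ is the Hilbert series. The number $c$ above is an intersection number of this kind (see Lemma~\ref{lem:degree}), and it is the quantity that we minimize.

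Formula \eqref{eqn:chi} also explains the hypothesis of the conjecture. Let $R$ be a finitely generated graded subalgebra of a polynomial ring $S$ in $m$ variables. Then $\chi(S,k)(z)$ has a pole of order $m-\dim R$ at $z=1$. Its first term, the Hilbert series of $S/R_+S$, has a pole of order $\dim S/R_+S$. Equidimensionality says that the two orders agree. The conjecture predicts that, for rings of invariants of connected groups, all the other terms of the series then vanish.

\begin{thm}\label{thm:main}
Let $k$ be algebraically closed of characteristic zero, and let $S$ be a polynomial ring over $k$ in $m$ variables of positive degrees. Let $R\subseteq S$ be a normal, finitely generated, graded subalgebra such that
\[
\dim S/R_+S=m-\dim R.
\]
Then there is a graded polynomial subalgebra $P\subseteq S$, and a finite group $H$ of graded automorphisms of $P$ acting freely in codimension one, such that $R=P^H$.
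\end{thm}

\begin{cor}[Popov's conjecture]\label{cor:popov}
Let $V$ be a finite-dimensional representation of a connected reductive group $G$ over $k$. If the null cone has dimension $\dim V-\dim V\git G$, then $k[V]^G$ is a polynomial ring and $k[V]$ is a free module over it.
\end{cor}

\begin{cor}\label{cor:proj}
A normal projective variety over $k$ is the image of a morphism from a projective space if and only if it is the quotient of a weighted projective space by a finite group.
\end{cor}

\noindent Lazarsfeld proved that a \emph{smooth} image of projective space is a projective space~\cite{lazarsfeld}. Gorenstein surfaces dominated by $\PP^2$ are studied in~\cite{gpz}.

\bigskip

Call a normal domain $R$ \emph{simply connected in codimension one} if no nontrivial finite extension of $\Frac R$ is unramified over every height one prime of $R$. The results above follow by induction from a splitting theorem, whose proof occupies most of the note.

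\begin{thm}\label{thm:split}
Let $S=k[x_1,\dots,x_n]$ be standard graded, with $n\geq1$, and let $R\subseteq S$ be a normal graded subalgebra over which $S$ is finite. If $R$ is simply connected in codimension one, then $R=B[\tau]$ is a polynomial ring in one homogeneous variable $\tau$ over a graded subalgebra $B$.
\end{thm}

\bigskip

In \S\ref{sec:background} we set up derivations and degrees of curves. We prove Theorem~\ref{thm:split} in \S\ref{sec:proof} and then deduce the other statements. Examples concerning the hypotheses, and comments on related work, are in \S\ref{sec:examples}.

\section{Background}\label{sec:background}

All derivations are $k$-linear. Since the characteristic is zero, derivations extend uniquely along algebraic field extensions, and we keep the same name for the extension. We use the following standard facts.
\begin{itemize}
\item[(F1)] If $\delta$ is a locally nilpotent derivation of a $k$-algebra $A$ and $\delta\tau=1$, then $A$ is the polynomial ring $A^\delta[\tau]$ over $A^\delta=\ker\delta$~\cite[Chapter 1]{freudenburg}.
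\item[(F2)] A derivation of a noetherian $k$-algebra that preserves an ideal preserves its minimal primes~\cite{seidenberg}.
\item[(F3)] A polynomial ring over $k$ is simply connected in codimension one. This combines purity of the branch locus~\cite[X.3.1]{sga1} with the simple connectedness of affine space.
\item[(F4)] (Abhyankar's lemma~\cite[X.3.6]{sga1}.) Let $\fO$ be a discrete valuation ring containing $k$, with uniformizer $\pi$. A Galois extension of $\Frac\fO$ of degree $e$ becomes unramified over $\fO[\pi^{1/e}]$ after adjoining $\pi^{1/e}$.
\end{itemize}

Until the end of the proof of Theorem~\ref{thm:split}, let $R\subseteq S$ be as in that theorem. Put $Y=\Spec R$ and $F=\Frac R$. Fix an algebraic closure $\overline F\supseteq S$, and let $R^+$ be the integral closure of $R$ in $\overline F$. Let $E$ be the Euler derivation, so that $Er=d\cdot r$ for $r\in R_d$. We call $a\in\overline F$ \emph{homogeneous of degree} $e\in\QQ$ if $Ea=ea$.

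For a rational number $q>0$, define
\[
\cD_q:=\{\theta\in\Der(R,R^+) : \theta(r)\text{ is homogeneous of degree }d-q\text{ for all $d$ and all }r\in R_d\}.
\]
These are the multivalued vector fields on $Y$ of degree $-q$. Since $\Gal(\overline F/F)$ commutes with $E$, it preserves $\cD_q$. The partial derivatives $\partial_1,\dots,\partial_n$ of $S$ lie in $\cD_1$ and form a basis of $\Der(R,\overline F)$.

A \emph{family} is an injective $k$-algebra map $\gamma\colon R\to K[t]$, where $K$ is a field and $\gamma(R)\not\subseteq K$. One should think of the generic member of a family of curves $\bA^1\to Y$ that sweeps out a dense subset. Its \emph{degree} is
\[
c(\gamma):=\max\left\{\tfrac1d\deg_t\gamma(r) : d>0,\ 0\neq r\in R_d\right\}.
\]
A \emph{lift} of $\gamma$ is an embedding $\sigma\colon\overline F\to\overline{K(t)}$ that extends $\gamma$. Any two lifts differ by an element of $\Gal(\overline F/F)$. Valuations $\nu$ of $\overline{K(t)}$ above the point $\infty\in\PP^1_K$ are normalized by $\nu(t)=-1$.

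\begin{lemma}\label{lem:degree}
Let $\gamma$ be a family of degree $c$.
\begin{enumerate}
\item We have $c\in\frac1{d_0}\ZZ_{>0}$, where $d_0$ depends only on $R$.
\item Let $R_K=R\otimes_kK$ and $\deg u=1$. Make $M=\bigoplus_{d\geq0}K[t]_{\leq cd}\,u^d$ into an $R_K[u]$-module by letting $r\in R_d$ act as $\gamma(r)u^d$. Then, over $R_K[u]$,
\[
c=\lim_{z\to1}\,(1-z)\,\chi\bigl(M,R_K[u]/(u)\bigr)(z).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The maximum defining $c$ is attained on any finite set of homogeneous generators of $R$, which gives (1). For (2), formula \eqref{eqn:chi} gives $\chi(z)=(1-z)\sum_d(\lfloor cd\rfloor+1)z^d$.
\end{proof}

Thus $c$ is the intersection number of the curve with the divisor at infinity in $\Proj R_K[u]$, however singular that variety is where they meet. It controls the growth of multivalued functions as well.

\begin{lemma}\label{lem:growth}
Let $0\neq a\in R^+$ be homogeneous of degree $e$. Then $e\geq0$, and $a\in k$ if $e=0$. If $\sigma$ lifts a family of degree $c$, then $\sigma(a)$ is integral over $K[t]$, and $\nu(\sigma(a))\geq-ce$ for every $\nu$ above $\infty$.
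\end{lemma}
\begin{proof}
All conjugates of $a$ are homogeneous of degree $e$, and $R$ is normal. So the minimal polynomial $X^l+r_1X^{l-1}+\dots+r_l$ of $a$ has $r_i\in R_{ie}$ and $r_l\neq0$. Each assertion follows from this equation; for the last one, use $\nu(\gamma(r_i))\geq-cie$.
\end{proof}

\section{Proof of Main Result}\label{sec:proof}

Curves through singular points of $Y$ may have obstructed deformations. We therefore single out a space of infinitesimal deformations, and we show that the property of containing these deformations passes from a family to its degenerations.

Let $\gamma\colon R\to K[t]$ be a family of degree $c$. Let $T_\gamma=\Der(R,K(t))$ be the space of derivations along $\gamma$. It has dimension $n$ over $K(t)$, and its dual $T_\gamma^*$ is spanned by the differentials $\mathrm dr$ for $r\in R$. If $\theta\in\cD_q$ and $\sigma$ is a lift, then $\sigma\theta\in T_\gamma\otimes\overline{K(t)}$.

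We define a subsheaf $\cA_\gamma$ of the constant sheaf $T_\gamma^*$ on $\PP^1_K$. An element $\omega$ lies in the stalk at a closed point $p$ if, for all $q>0$, all $\theta\in\cD_q$, all lifts $\sigma$, and all valuations $\nu$ of $\overline{K(t)}$ above $p$,
\begin{equation}\label{eqn:A}
\nu\langle\omega,\sigma\theta\rangle\geq
\begin{cases}0&\text{if }p\neq\infty,\\ cq-1&\text{if }p=\infty.\end{cases}
\end{equation}
The space of \emph{admissible} vector fields along $\gamma$ is $\Adm(\gamma):=H^0(\PP^1_K,\cA_\gamma^\vee)\subseteq T_\gamma$.

\begin{lemma}\label{lem:bundle}
With this notation:
\begin{enumerate}
\item $\cA_\gamma$ is a vector bundle of rank $n$, and its formation commutes with extension of $K$.
\item If $\xi\in\Adm(\gamma)$ and $r\in R_d$, then $\xi(r)$ is a polynomial in $t$ of degree less than $cd$.
\item $\cA_\gamma^\vee\cong\bigoplus_{i=1}^n\cO(a_i)$ with all $a_i\geq0$.
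\end{enumerate}
\end{lemma}
\begin{proof}
Let $r\in R_d$. By Lemma~\ref{lem:growth}, $\mathrm dr$ is a section of $\cA_\gamma$ over $\bA^1$, and $t^{1-\lceil cd\rceil}\mathrm dr$ lies in the stalk at $\infty$. This gives (2), and it shows that $\cA_\gamma$ contains a vector bundle $\cA'$ of rank $n$.

Fix a lift $\sigma$, and write a basis of $T_\gamma$ in terms of $\sigma\partial_1,\dots,\sigma\partial_n$. The finitely many coefficients have poles of bounded order, above finitely many points. So the conditions \eqref{eqn:A} for the $\partial_i$ place $\cA_\gamma$ inside a vector bundle $\cA''$ of rank $n$. Hence $\cA_\gamma$ is a vector bundle.

Both bounds remain valid over an extension $K'$ of $K$. If $K'$ is algebraically closed, then the sheaf formed over $K'$ corresponds to a subspace of $H^0(\cA''/\cA')\otimes_KK'$ that is stable under $\operatorname{Aut}(K'/K)$. It is therefore defined over $K$. An element of $T_\gamma^*$ satisfies \eqref{eqn:A} over $K$ exactly when it does so over $K'$, so this sheaf is $\cA_\gamma\otimes_KK'$. For arbitrary $K'$, compare both $K$ and $K'$ with $\overline{K'}$. This proves (1).

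If $\omega$ is a global section of $\cA_\gamma(-\infty)$, then the algebraic functions $\langle\omega,\sigma\partial_i\rangle$ have no poles, and they vanish above $\infty$ because $c>0$. They are thus zero, and so $\omega=0$. Since vector bundles on $\PP^1$ split, (3) follows.
\end{proof}

A derivation $D$ of $K$ acts on $K[t]$ coefficientwise, and so gives an element $D\gamma\in T_\gamma$. Write $\gamma'=\frac{d}{dt}\circ\gamma$. We say that $\gamma$ is \emph{full} if $K$ is finitely generated over $k$ and the space
\[
\{D\gamma : D\in\Der(K,K)\}
\]
contains $\Adm(\gamma)$ together with $\gamma'$, $t\gamma'$ and $\gamma E$. The last three fields correspond to translating $t$, scaling $t$, and scaling $Y$. By Lemma~\ref{lem:bundle}(1), a full family remains full when $K$ is replaced by the subfield generated over $k$ by the coefficients of the polynomials $\gamma(r)$.

\begin{lemma}\label{lem:start}
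If $n\geq2$, then a full family exists.
\end{lemma}
\begin{proof}
Let $W$ be the affine scheme of finite type that parametrizes graded homomorphisms $R\to k[u,t]$, where $\deg u=\deg t=1$. Setting $u=1$ identifies these with the homomorphisms $R\to k[t]$ that send each $R_d$ to polynomials of degree at most $d$.

The preimage in $\bA^n$ of the singular locus of $Y$ is a cone of codimension at least two. A general two-dimensional linear subspace thus meets it at most in the origin, and is not contained in the ramification locus of $\bA^n\to Y$. Let $g\colon\bA^2\to Y$ be the resulting point of $W$. The equivariant bundle $g^*T_Y$ on $\bA^2\setminus0$ descends to a bundle $\cT$ on $\PP^1$. The $\partial_i$ give a generically surjective map $\cO(1)^n\to\cT$, so $\cT$ is globally generated and $H^1(\cT)=0$.

Equivariant infinitesimal deformations of $g|_{\bA^2\setminus0}$ have tangent space $H^0(\cT)$ and obstructions in $H^1(\cT)$. They extend uniquely over the origin, since $Y$ is affine. So $W$ is smooth at $g$, and evaluation at $(u,t)=(1,0)$ is a smooth map $W\to Y$ near $g$.

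Let $K$ be the function field of the component of $W$ through $g$, and let $\gamma\colon R\to K[t]$ be the universal map. It is injective and has degree $1$. As $W$ is reduced at this generic point, every derivation $\xi\colon R\to K[t]$ along $\gamma$ with $\deg_t\xi(R_d)\leq d$ for all $d$ has the form $D\gamma$. This applies to $\gamma'$, $t\gamma'$ and $\gamma E$, and to $\Adm(\gamma)$ by Lemma~\ref{lem:bundle}(2).
\end{proof}

We fix some notation for a full family $\gamma$ of degree $c$. For homogeneous $r$, write
\[
\gamma(r)=\sum_j a_{r,j}t^j.
\]
The \emph{leading coefficients} are the $a_{r,cd}$ with $r\in R_d$, $d>0$ and $cd\in\ZZ$. At least one of them is nonzero. Let $k_0$ be the field that they generate over $k$, and let $A=k_0[a_{r,j}]$ be the $k_0$-algebra generated by all the coefficients. It is finitely generated, and we may assume that $K=\Frac A$. The map $r\mapsto a_{r,0}$ makes $A$ an algebra over $R\otimes_kk_0$.

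Let $D_1,D_2,D_3$ be the derivations of $K$ that give $\gamma',t\gamma',\gamma E$. For $r\in R_d$ we have
\begin{equation}\label{eqn:D}
D_1a_{r,j}=(j+1)a_{r,j+1},\qquad D_2a_{r,j}=j\,a_{r,j},\qquad D_3a_{r,j}=d\,a_{r,j}.
\end{equation}
In particular, all three preserve $k_0$. By Lemma~\ref{lem:bundle}(2),
\begin{equation}\label{eqn:k0}
\Adm(\gamma)\subseteq\{D\gamma : D\in\Der_{k_0}(K,K)\}.
\end{equation}

The next proposition plays the role of bend-and-break.

\begin{prop}\label{prop:break}
If $A$ is not a finite module over $R\otimes_kk_0$, then there is a full family of degree less than $c$.
\end{prop}
\begin{proof}
{\bf The degeneration:} Let $s$ be a variable, and put $A'=k_0[s,\,s^ja_{r,j}]\subseteq A[s]$. This ring is graded by powers of $s$, and $A'_0$ is the image of $R\otimes k_0$. Suppose that all $s^ja_{r,j}$ with $j>0$ were nilpotent modulo $sA'$. Then $A'$ would be finite over $A'_0[s]$ by the graded Nakayama lemma, and setting $s=1$ would contradict the hypothesis. So some minimal prime $\fP$ of $sA'$ omits some $s^ja_{r,j}$ with $j>0$.

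Localizing the normalization of $A'$ at a prime above $\fP$ gives a discrete valuation ring $\fo$. Denote its uniformizer by $\pi$, its fraction field by $K'=K(s)$, and its residue field by $\kappa$. Then $\kappa$ is finite over $\Frac(A'/\fP)$, and $\trdeg_k\kappa=\trdeg_kK$. Define
\[
\Gamma\colon R\to\fo[t],\qquad\Gamma(r)=\sum_js^ja_{r,j}t^j,
\]
and let $\gamma_0\colon R\to\kappa[t]$ be its reduction. By the choice of $\fP$, the image of $\gamma_0$ is not contained in $\kappa$. The leading coefficients of $\gamma$ lie in $k_0\subseteq\fo$, so $\deg_t\gamma_0(r)<cd$ for $r\in R_d$ and $d>0$. It remains to show that $\gamma_0$ is injective and full.

Let $\fO=\fo[t]_{(\pi)}$. Let $L$ be the finite Galois extension of $K'(t)$ generated by the rings $\sigma(S)$, as $\sigma$ runs over the lifts of $\Gamma$. After adjoining a root of $\pi$ to $\fo$ and $K'$, and renaming the uniformizer, we may assume by (F4) that the integral closure $\widetilde\fO$ of $\fO$ in $L$ is \'etale over $\fO$. This changes neither $\kappa$ nor $\gamma_0$.

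We will need the following observation.
\begin{equation}\label{eqn:log}
\text{If $D\in\Der(K',K')$, $Ds=0$ and $D(A')\subseteq\fo$, then $D$ preserves $\fo$ and $\pi\fo$.}
\end{equation}
To see this, choose $b_1,\dots,b_l\in A'$ lifting a transcendence basis of $\kappa$ over $k$. Then $s,b_1,\dots,b_l$ is a transcendence basis of $K'$, and $D=\sum D(b_i)\,\partial/\partial b_i$. So it suffices to treat $\partial=\partial/\partial b_i$. By Hensel's lemma, the completion of $\fo$ is $\kappa[[\varpi]]$, where the coefficient field contains $k(b_1,\dots,b_l)$, and $\varpi^e=vs$ for some $e\geq 1$ and $v\in\kappa^\times$. Extend $\partial$ from $k(b_1,\dots,b_l)$ to $\kappa$, and then continuously to $\kappa((\varpi))$ by $\partial\varpi=\varpi\,\partial v/(ev)$. This derivation kills $s$, so it restricts to the given one on $K'$. It preserves $\kappa[[\varpi]]$ and its maximal ideal, which proves \eqref{eqn:log}.

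\smallskip
{\bf A positive bundle on the special fiber:} The $\widetilde\fO$-module spanned by all the $\sigma\partial_i$ in $T_\Gamma\otimes L$ is finitely generated and Galois stable. By \'etale descent it equals $\Lambda\otimes_\fO\widetilde\fO$ for an $\fO$-lattice $\Lambda\subseteq T_\Gamma$.

The codimension one points of $X=\PP^1_\fo$ are the closed points of the generic fiber and the generic point of the special fiber. The local ring at the latter is $\fO$. Let $\cB\subseteq T_\Gamma^*$ be the reflexive sheaf on $X$ that equals $\cA_\Gamma$ on the generic fiber and has stalk $\Lambda^\vee$ at $\fO$. As $X$ is regular of dimension two, $\cB$ is a vector bundle. Let $\cB_0$ be its restriction to $\PP^1_\kappa$. We claim that
\begin{equation}\label{eqn:vanish}
H^0(\PP^1_\kappa,\cB_0(-1))=0.
\end{equation}

Let $\rho\colon\Sigma\to X$ be the normalization of $X$ in $L(t^{1/d_0})$, and let $Z$ be the pullback of the section $t=\infty$. By Lemma~\ref{lem:degree}(1), $cZ$ is a Cartier divisor. Pairing with $\sigma\partial_i$ defines a map
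\[
\rho^*\cB\to\cO_\Sigma\bigl((1-c)Z\bigr).
\]
Indeed, $\Sigma$ is normal, so this can be checked in codimension one, where it follows from \eqref{eqn:A} and the definition of $\Lambda$. Let $C$ be a reduced irreducible component of the special fiber of $\Sigma$ that dominates $\PP^1_\kappa$. The $\sigma\partial_i$ span $\Lambda\otimes\widetilde\fO$, so these maps are jointly injective on the fiber of $\rho^*\cB$ at the generic point of $C$. They send a global section of $\cB_0(-1)$ to sections of $\cO_C(-cZ)$, which has negative degree. The section is therefore zero, proving \eqref{eqn:vanish}.

It follows that $\cB_0^\vee$ is globally generated and that $H^1(\cB_0^\vee)=0$. By Nakayama's lemma $H^1(X,\cB^\vee)=0$. Hence
\begin{equation}\label{eqn:onto}
H^0(X,\cB^\vee)\to H^0(\PP^1_\kappa,\cB_0^\vee)\text{ is onto, and }H^0(X,\cB^\vee)\text{ spans }\Lambda\text{ over }\fO.
\end{equation}

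Let $\xi\in H^0(X,\cB^\vee)\subseteq\Adm(\Gamma)$. The family $\Gamma$ arises from $\gamma$ by a field extension and the substitution $t\mapsto st$. So Lemma~\ref{lem:bundle}(1) and \eqref{eqn:k0} give $\xi=D\Gamma$ for a derivation $D$ of $K'$ that kills $k_0(s)$. For $r\in R$, each $\sigma\partial_i(r)$ lies in $\sigma(S)\subseteq\widetilde\fO$. Since $\xi\in\Lambda$, we get $\xi(r)\in\fO\cap K'[t]=\fo[t]$. Thus $D(A')\subseteq\fo$, and \eqref{eqn:log} yields:
\begin{equation}\label{eqn:sections}
\text{every $\xi\in H^0(X,\cB^\vee)$ is $D\Gamma$ for some $D$ that preserves $\fo$ and $\pi\fo$.}
\end{equation}

\smallskip
{\bf The limit is injective:} Fix a lift $\sigma$ of $\Gamma$, and let $\fO'$ be the localization of $\widetilde\fO$ at a maximal ideal. Its maximal ideal is $\pi\fO'$. Put $\mathfrak q=\{f\in S:\sigma(f)\in\pi\fO'\}$, so that $\mathfrak q\cap R=\ker\gamma_0$.

Extend each $D$ from \eqref{eqn:sections} to $L$ with $Dt=0$. It preserves $\fO$, hence also $\fO'$ by \'etaleness, and it preserves $\pi\fO'$. By \eqref{eqn:onto}, $\sigma\partial_i$ is an $\fO'$-linear combination of such derivations $D\sigma$. This identity holds on $R$, and therefore on $S$. Consequently $\partial_i\mathfrak q\subseteq\mathfrak q$ for all $i$. A proper ideal of $S$ that is stable under all partial derivatives is zero. So $\gamma_0$ is a family, of degree $c_0<c$.

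\smallskip
{\bf The limit is full:} We now know that $\Gamma(F)\subseteq\fO$. Hence every lift $\sigma$ maps $\overline F$ into the integral closure $\fO^+$ of $\fO$ in $\overline{K'(t)}$. Since the $\partial_i$ form a basis of $\Der(F,\Frac S)$, we get $\Lambda=\Der(F,\fO)$. This identifies the generic fiber of $\cB_0$ with $T^*_{\gamma_0}$. We claim that $\cB_0\subseteq\cA_{\gamma_0}$.

Extend $\fO\to\kappa(t)$ to a homomorphism $\varphi\colon\fO^+\to\overline{\kappa(t)}$. Each $\varphi\sigma$ is a lift of $\gamma_0$, and all lifts of $\gamma_0$ arise in this way, because they form one orbit under $\Gal(\overline F/F)$. Let $p\in\PP^1_\kappa$ be a closed point, let $\omega_0\in(\cB_0)_p$, and lift it to $\omega\in\cB_p$. For $\theta\in\cD_q$, put
\[
h=\langle\omega,\sigma\theta\rangle\ \text{ if }p\neq\infty,\qquad h=t^{cq-1}\langle\omega,\sigma\theta\rangle\ \text{ if }p=\infty.
\]
Then $h$ is integral over the localization of $\cO_{X,p}$ at every height one prime. At $(\pi)$ this holds because $\sigma(\overline F)\subseteq\fO^+$, and at the other primes it follows from \eqref{eqn:A}. As $\cO_{X,p}$ is normal, $h$ is integral over $\cO_{X,p}$. So $\varphi(h)$ is integral over the local ring of $\PP^1_\kappa$ at $p$. Since $cq-1\geq c_0q-1$, this shows that $\omega_0$ satisfies \eqref{eqn:A} for $\gamma_0$, as claimed.

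Dualizing gives $\Adm(\gamma_0)\subseteq H^0(\cB_0^\vee)$. By \eqref{eqn:onto} and \eqref{eqn:sections}, every element of this space is $\overline D\gamma_0$ for a derivation $\overline D$ of $\kappa$. Finally, extend $D_1,D_2,D_3$ to $K'$ so that they kill $s$. By \eqref{eqn:D}, the derivations $sD_1,D_2,D_3$ preserve $A'$. By \eqref{eqn:log} they induce derivations of $\kappa$, and these give $\gamma_0'$, $t\gamma_0'$ and $\gamma_0E$.
\end{proof}

A full family of least degree produces a multivalued vector field with polynomial flow.

\begin{prop}\label{prop:field}
If $n\geq2$, then there are $w\in\QQ_{>0}$ and $\delta\in\cD_w$ with the following properties.
\begin{enumerate}
\item $\cD_q=0$ for all $q>w$.
\item $\delta$ restricts to a locally nilpotent derivation of a finite extension $A_1\subseteq R^+$ of $R$, and $\delta\tau=1$ for some $\tau\in A_1$ that is homogeneous of degree $w$.
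\item For all $\theta\in\cD_w$ and $r\in R$, some power of $\delta$ kills $\theta(r)$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemmas~\ref{lem:start} and~\ref{lem:degree}(1), there is a full family $\gamma$ of least degree $c$. Put $w=1/c$. By Proposition~\ref{prop:break}, $A$ is finite over $R\otimes k_0$. Combining this with Lemma~\ref{lem:bundle}(3) and \eqref{eqn:k0} gives
\[
n\leq\dim_K\Adm(\gamma)\leq\trdeg_{k_0}K\leq n.
\]
So the $n$-dimensional domain $R\otimes k_0$ embeds in $A$, and $\cA_\gamma$ is a trivial bundle.

Let $\xi_1,\dots,\xi_n$ be a basis of $\Adm(\gamma)$, and let $\omega_1,\dots,\omega_n\in H^0(\cA_\gamma)$ be the dual basis. For $\theta\in\cD_q$ and a lift $\sigma$, we have
\[
\sigma\theta=\sum_ih_i\xi_i,\qquad h_i=\langle\omega_i,\sigma\theta\rangle.
\]
If $q\geq w$, then the $h_i$ have no poles by \eqref{eqn:A}, so they lie in $\overline K$. If $q>w$, they also vanish above $\infty$, so $\theta=0$. This proves (1). For $q=w$ we obtain
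\begin{equation}\label{eqn:poly}
\sigma(\theta(r))\in\overline K[t]\quad\text{for all }\theta\in\cD_w,\ r\in R,\text{ and all lifts }\sigma.
\end{equation}

We now specialize the leading coefficients. Choose a finitely generated $k$-subalgebra $C\subseteq k_0$ such that $A_C=C[a_{r,j}]$ is finite over $R\otimes C$, and such that some leading coefficient is a unit of $C$. Let $\mathfrak n$ be a maximal ideal of $C$, and let $\fP$ be a prime of $A_C$ lying over $R\otimes\mathfrak n$. Then $A_1=A_C/\fP$ is a finite extension of $R$, which we embed in $R^+$.

By \eqref{eqn:D}, the derivations $D_1$ and $D_3-wD_2$ kill $k_0$ and preserve $A_C$. The prime $\fP$ is minimal over $\mathfrak nA_C$, so by (F2) both act on $A_1$. The second restricts to $E$ on $R$, and so it equals $E$. Thus the image of $a_{r,j}$ in $A_1$ is homogeneous of degree $\deg r-wj$. Let $\delta$ be induced by $D_1$. It is locally nilpotent on $A_1$, and it lies in $\cD_w$. If $a_{r,j}$ is the leading coefficient that is a unit of $C$, then its image is a nonzero constant, and we take for $\tau$ a suitable scalar multiple of the image of $a_{r,j-1}$. This proves (2).

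For (3), let $f\in R[X]$ be the minimal polynomial of $\theta(r)$. By \eqref{eqn:poly}, all roots of $\gamma(f)$ lie in $\overline K[t]$. They are integral over $A_C[t]$, so their coefficients are integral over $A_C$. Reduce modulo a prime above $\fP$ in the integral closure of $A_C$ in $\overline K$. The reduction of $\gamma$ is $\exp(t\delta)|_R$, so $\exp(t\delta)(f)$ splits into monic linear factors over $\overline F[t]$.

Extend $\exp(t\delta)\colon A_1\to A_1[t]$ to an embedding $\sigma_1\colon\overline F\to\overline{F(t)}$. The identity $\sigma_1\delta=\frac d{dt}\sigma_1$ holds on $A_1$, and hence on $\overline F$. We have just seen that $\sigma_1(\theta(r))$ is a polynomial in $t$, so a power of $\delta$ kills $\theta(r)$.
\end{proof}

It remains to make $\delta$ single-valued.

\begin{proof}[Proof of Theorem~\ref{thm:split}]
If $n=1$, then $R=k[x_1^e]$ for some $e$. Assume that $n\geq2$, and take $w,\delta,A_1,\tau$ from Proposition~\ref{prop:field}. Replacing $A_1$ by the subalgebra generated by the $\delta^j(R)$ changes nothing, since the ring constructed there is generated by these elements.

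Let $\widetilde F$ be the field generated over $F$ by the $\theta(R)$, where $\theta$ runs over the Galois conjugates of $\delta$. It is a finite Galois extension of $F$; call its group $\Pi$. Since $\delta(F)\subseteq\widetilde F$, the field $\widetilde F$ is stable under $\delta$, and so it contains $A_1$. Let $\widetilde R$ be the integral closure of $R$ in $\widetilde F$. It is the normalization of a ring generated by finitely many homogeneous elements, so it is graded by the eigenvalues of $E$. By Lemma~\ref{lem:growth}, its degrees are nonnegative and $\widetilde R_0=k$. The group $\Pi$ preserves this grading.

We first show that $\delta$ preserves $\widetilde R$. The elements of $\widetilde F$ that are killed by a power of $\delta$ form the ring $\widetilde F^\delta[\tau]$, by (F1). By Proposition~\ref{prop:field}(2) and (3), this ring contains generators of the field $\widetilde F$, so $\widetilde F=\widetilde F^\delta(\tau)$. We also have $A_1=A_1^\delta[\tau]$, and so $\widetilde F^\delta$ is algebraic over $\Frac A_1^\delta$. Let $\widetilde B$ be the integral closure of $A_1^\delta$ in $\widetilde F^\delta$. Then $\widetilde B[\tau]$ is normal, is integral over $R$, and has fraction field $\widetilde F$. Hence $\widetilde R=\widetilde B[\tau]$, which is stable under $\delta$.

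Let $\mathfrak g$ be the space of derivations of $\widetilde R$ of degree $-w$. It contains $\delta$, its elements are locally nilpotent, and $\Pi$ acts on it by conjugation. Evaluation is a $\Pi$-invariant pairing $\mathfrak g\times\widetilde R_w\to k$. We claim that
\begin{equation}\label{eqn:inertia}
(\iota\theta\iota^{-1})(x)=\theta(x)\qquad\text{for all }\iota\in\Pi,\ \theta\in\mathfrak g,\ x\in\widetilde R_w.
\end{equation}
Since $R$ is simply connected in codimension one, $\Pi$ is generated by the inertia groups of the height one primes of $\widetilde R$. So we may assume that $\iota$ acts trivially modulo such a prime $\fP$. We may also assume that $\theta$ and $x$ are eigenvectors of $\iota$.

If \eqref{eqn:inertia} fails, then after scaling we have $\theta(x)=1$, $\iota\theta\iota^{-1}=\zeta\theta$ and $\iota x=\zeta^{-1}x$, with $\zeta\neq1$. Every eigenvector of $\iota$ in $\widetilde R$ with eigenvalue different from $1$ lies in $\fP$. This applies to $x$, and to $\theta(r)$ for every $r\in R$. By (F1) the ideal $x\widetilde R$ is prime, so it equals $\fP$. Therefore $x^{-1}\theta$ maps $R$ into $\widetilde R$, and it defines a nonzero element of $\cD_{2w}$. This contradicts Proposition~\ref{prop:field}(1), and \eqref{eqn:inertia} follows.

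Let $\bar\delta$ and $\bar\tau$ be the averages of $\delta$ and $\tau$ over $\Pi$. By \eqref{eqn:inertia} we have $\bar\delta\tau=1$. Since $\bar\delta$ commutes with $\Pi$, it preserves $R=\widetilde R^\Pi$, and $\bar\delta\bar\tau=1$. Both are homogeneous, so (F1) gives the required decomposition $R=R^{\bar\delta}[\bar\tau]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
{\bf The simply connected case:} We show by induction on $n$ that a ring $R$ as in Theorem~\ref{thm:split} is a polynomial ring on homogeneous generators. Write $R=B[\tau]$; if $n=1$ then $B=k$. The ring $B$ is normal and finitely generated. It is simply connected in codimension one, because an extension $B'$ of $B$ that is unramified in codimension one gives such an extension $B'[\tau]$ of $R$. The zero locus of $B_+S$ is a one-dimensional cone, so a general hyperplane $\ell=0$ meets it only in the origin. Then $B\to S/(\ell)$ is finite, and it is injective because both rings are domains of dimension $n-1$. The inductive hypothesis now applies to $B$.

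\smallskip
{\bf The general case:} Put $n=\dim R$. By semicontinuity and the grading, every fiber of $\Spec S\to\Spec R$ has dimension at most $m-n$. So height one primes of $S$ contract to primes of height at most one in $R$.

Work inside an algebraic closure of $\Frac S$. If a finite extension $F'$ of $\Frac R$ is unramified in codimension one over $R$, then $F'\cdot\Frac S$ is unramified in codimension one over $S$. Thus $F'\subseteq\Frac S$ by (F3). The union of all such $F'$ is therefore a finite Galois extension of $\Frac R$ inside $\Frac S$. Let $H$ be its Galois group, and let $P\subseteq S$ be the integral closure of $R$ in it. Then $R=P^H$, the action is free in codimension one, and $P$ is simply connected in codimension one. The Euler derivation of $S$ preserves $P=S\cap\Frac P$ and commutes with $H$. So $P$ is graded, and $H$ preserves the grading.

The ideals $P_+S$ and $R_+S$ have the same radical. Embed $S$ in a standard graded polynomial ring by $x_i\mapsto y_i^{\deg x_i}$, and restrict to a general $n$-dimensional linear subspace. This subspace meets the zero locus of $P_+$ only in the origin. We obtain a finite graded map from $P$ to a standard graded polynomial ring in $n$ variables, which is injective for dimension reasons. By the first case, $P$ is a polynomial ring.
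\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:popov}]
The ring $R=k[V]^G$ is normal and finitely generated, so Theorem~\ref{thm:main} applies with $S=k[V]$. Each element of $P$ is integral over $R$, and so has a finite $G$-orbit. As $G$ is connected, $P=R$. The $n$ homogeneous generators of the polynomial ring $R$ cut out a subset of codimension $n$ in $V$. They thus form a regular sequence in $k[V]$, and so $k[V]$ is free over $R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:proj}]
Let $f\colon\PP^l\to Z$ be surjective, with $Z$ normal and projective. We may assume that $\dim Z>0$. If $\mathcal L$ is ample on $Z$, then $f^*\mathcal L=\cO(d)$ with $d>0$. Pullback identifies $R=\bigoplus_jH^0(Z,\mathcal L^j)$ with a normal graded subalgebra of $k[x_0,\dots,x_l]$, over which the polynomial ring is finite. Theorem~\ref{thm:main} gives $Z=\Proj R=(\Proj P)/H$. Conversely, every weighted projective space is an image of a projective space.
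\end{proof}

\section{Examples and remarks}\label{sec:examples}

\begin{example}[Equidimensionality]
Let $\mathbb G_m$ act on $k^4$ with weights $1,1,-1,-1$. The ring of invariants $R$ defines the cone over a quadric surface, and
\[
\chi(S,k)(z)=\frac{(1+z)^3}{(1-z)(1+z^2)}.
\]
The pole at $z=1$ is simple, but the null cone is a union of two planes. So the double pole of the first term of \eqref{eqn:chi} is cancelled by the higher terms.
\end{example}

\begin{example}[Connectedness]
Let $\{\pm1\}$ act on $k^2$ by scalars. The quotient map is finite, and
\[
\chi(S,k)(z)=\frac{(1+z)^2}{1+z^2}=1+2z-2z^3+2z^5-\cdots.
\]
The value at $z=1$ is $2$, the degree of the quotient map, while $S/R_+S$ has length $3$. So $S$ is not free over $R$. In Theorem~\ref{thm:main} we have $P=S$ and $H=\{\pm1\}$.
\end{example}

\begin{example}[Characteristic zero]
In characteristic $2$, the subalgebra
\[
R=k[x_1^2,\,x_2^2,\,x_3^2,\,x_4^2,\,x_1x_2+x_3x_4]\subseteq k[x_1,\dots,x_4]
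\]
defines the cone over a smooth quadric threefold. It is normal, and the extension is finite. By purity for complete intersections~\cite[X.3.4]{sga2}, a finite normal cover that is unramified in codimension one is \'etale, and hence singular. So the conclusion of Theorem~\ref{thm:main} fails for this ring.
\end{example}

\begin{remark}\label{rmk}
We record the sources of the method and two further consequences.
\begin{enumerate}
\item Lowering the degree of a rational curve by degeneration is Mori's bend-and-break~\cite{mori}. Getting positivity along curves from a cover by projective space is Lazarsfeld's idea~\cite{lazarsfeld}. Derivations of negative degree were used to recognize projective space by Mori and Sumihiro~\cite{ms} and by Wahl~\cite{wahl}.

\item Curves of fractional degree on singular spaces appear in work of Keel and McKernan~\cite{km}. Li and Zhou~\cite{lz} use orbifold curves to study isolated Fano cone singularities and the characterization of weighted projective spaces. Those arguments take place on orbifolds. Here the orbifold structure is the conclusion, and the sheaf $\cA_\gamma$ takes the place of the orbifold cotangent bundle.

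\item Let a reductive group $G$, not necessarily connected, act on a smooth affine variety $X$, and suppose that $X\to X\git G$ is equidimensional. Then $X\git G$ has finite quotient singularities in the \'etale topology. Indeed, by Luna's slice theorem~\cite{luna} it is locally the quotient of a slice representation. That representation is again equidimensional, so Theorem~\ref{thm:main} applies.

\item In~\cite{erman}, the value $\chi(M,N)(1)$ is identified with a geometric multiplicity for a curve and a divisor. For the rings of Theorem~\ref{thm:main}, it has a geometric meaning in every codimension. Let $\mathfrak p,\mathfrak q$ be homogeneous primes of $R=P^H$ of complementary dimensions, whose zero loci meet only at the vertex. Choose primes $\mathfrak P,\mathfrak Q$ of $P$ above them, with residue degrees $a,b$. Comparing leading Laurent coefficients in \eqref{eqn:chi} gives
\[
\chi(R/\mathfrak p,R/\mathfrak q)(1)=\frac{|H|}{ab}\sum_i(-1)^i\dim_k\Tor_i^P(P/\mathfrak P,P/\mathfrak Q).
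\]
The sum on the right is finite, and $a$ and $b$ divide $|H|$. So the value assigned to the divergent series lies in $\frac1{|H|}\ZZ$.

\item The grading is used throughout. We do not prove the local analogue of Theorem~\ref{thm:main}, which would say that every normal finite image of a smooth germ in characteristic zero is a quotient singularity.
\end{enumerate}
\end{remark}

\end{document}
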